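\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in, centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Falconer's problem for dot products]{Falconer's problem for dot products in odd and even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is known that the dot products of a compact set $E\subset\R^d$ of Hausdorff dimension larger than $\frac{d+1}{2}$ fill a set of positive Lebesgue measure. We show that this exponent is sharp in every odd dimension $d\ge3$, so the analogue of Falconer's conjecture for dot products is false. In every even dimension we show that it can be lowered by an absolute constant.
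\end{abstract}

\maketitle

\section{Introduction}

For compact sets $E,F\subset\R^d$, $d\geq2$, define the \emph{dot product set}
$$
E\cdot F:=\{x\cdot y:\ x\in E,\ y\in F\}.
$$
Let $s(d)$ be the infimum of the numbers $s$ such that $\dim(E)>s$ implies $|E\cdot E|>0$. Here $\dim$ stands for Hausdorff dimension and $|\cdot|$ for Lebesgue measure. It is known that
\begin{equation}\label{known}
\frac d2\le s(d)\le\frac{d+1}{2}.
\end{equation}
The lower bound comes from Falconer's lattice example \cite{F85}. The upper bound appears in work of Eswarathasan--Iosevich--Taylor \cite{EIT} and Erdo\u{g}an--Hart--Iosevich \cite{EHI}. It also follows from \cite{F82}: if $\dim(E)>1$, the directions in which $E$ has a null projection form a set of dimension at most $d-\dim(E)$, while the directions of the points of $E$ form a set of dimension at least $\dim(E)-1$.

\begin{question*}
Is the exponent $\frac{d+1}2$ in \eqref{known} sharp? Or is $s(d)=\frac d2$, as in Falconer's conjecture for distances?
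\end{question*}

The discrete counterpart asks how few dot products $N$ points can determine. In the plane, the Szemer\'edi--Trotter exponent $\frac23$ for that problem was first improved by Hanson, Roche-Newton and Senger \cite{HRS}.

We answer the first question in all dimensions, and we determine $s(d)$ when $d$ is odd.

\begin{theorem}\label{odd}
Let $d\ge3$ be odd. There is a compact set $E\subset\R^d$ with
$$
\dim(E)=\frac{d+1}{2}\qquad\text{and}\qquad |E\cdot E|=0 .
$$
In particular $s(d)=\frac{d+1}2$.
\end{theorem}

\begin{theorem}\label{even}
There is an absolute constant $\beta>0$ such that, for every even $d\ge2$ and every compact $E\subset\R^d$,
$$
\dim(E)>\frac{d+1}{2}-\beta\ \Rightarrow\ |E\cdot E|>0 .
$$
\end{theorem}

We do not determine $s(d)$ for even $d$, and we do not compute $\beta$.

For distances, the bounds \eqref{known} go back to \cite{F85}, and the upper bound has been lowered many times. Three of the steps are
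\[
\begin{cases}
\frac54, & d=2, \quad\text{(Guth--Iosevich--Ou--Wang \cite{GIOW})}\\
\frac d2+\frac14, & d\ge4\text{ even},\quad\text{(Du--Iosevich--Ou--Wang--Zhang \cite{DIOWZ})}\\
\frac d2, & d\ge2,\quad\text{(OpenAI \cite{OAI}; see also \cite{BIY,ILLLR})}.
\end{cases}
\]
For dot products there are pinned versions of \eqref{known}, see \cite{BMS}, and better exponents under extra hypotheses, see \cite{EHI}. To our knowledge, neither bound in \eqref{known} had been improved for general sets in any dimension. Theorem \ref{odd} shows that the two problems have different answers. It resembles the situation for distances over finite fields, where Hart, Iosevich, Koh and Rudnev \cite{HIKR} showed that $\frac{d+1}{2}$ is sharp in odd dimensions.

Our starting point is the idea of \cite{DIOWZ}. There, a generic orthogonal projection onto a subspace of dimension $\frac d2+1$ makes a lower dimensional theorem available, and the planar numerology passes to all even dimensions. We project onto such a subspace and slice by a second one, chosen so that dot products are preserved. The use of a pair of orthogonal slices is modelled on the treatment of right angles in \cite{HKK}. This reduces Theorem \ref{even} to the following statement about two planar sets.

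\begin{theorem}\label{plane}
There is $\beta\in(0,\frac14)$ such that $|E\cdot F|>0$ whenever $E,F\subset\R^2$ are compact sets of dimension larger than $\frac32-\beta$.
\end{theorem}

As in \cite{GIOW,DIOWZ}, the proof separates light tubes from heavy ones. For distances the heavy tubes can be discarded, thanks to Orponen's radial projection theorem \cite{O}. For dot products the relevant tubes pass through the origin, and all of them may be heavy. We keep them and prove that they cancel. The estimate needed is a fractal uncertainty principle with the logarithmic phase of Dyatlov and Zahl \cite{DZ}, but for arbitrary Frostman measures. Its proof follows Bourgain and Dyatlov \cite{BD}, who treated Patterson--Sullivan measures, in combining linearization with a sum-product theorem.

The authors of \cite{DIOWZ} note that subspaces of dimension $\frac{d+1}{2}$ obstruct their method when $d$ is odd. We build the set in Theorem \ref{odd} out of such subspaces. As in the constructions of Keleti \cite{K} and M\'ath\'e \cite{Ma}, we deal with one pair of pieces at a time, at ever finer scales.

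\vspace{.1in}

\noindent\textbf{Notation.} We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the scale parameters, and $A\sim B$ if $A\lesssim B\lesssim A$. Measures are positive, finite and compactly supported, and $\hat\mu(\xi)=\int e^{-i\xi\cdot x}d\mu(x)$. A measure is \emph{$\alpha$-Frostman} if $\mu(B(x,r))\lesssim r^\alpha$ for all $x$ and $r$. The orthogonal projection onto $V$ is $P_V$, and $N_\delta$ is the $\delta$-covering number. Standard facts on Frostman measures and energies can be found in \cite{M}.

\section{Setup and main estimates}

We state three propositions and deduce the theorems from them. The first is the reduction to the plane.

\begin{proposition}\label{reduce}
Let $d=2m\ge4$ and $1<s<2$. If $E\subset\R^d$ is compact and $\dim(E)>m-1+s$, then there are compact sets $E_1,E_2\subset\R^2$ of dimension at least $s$ with $E_1\cdot E_2\subset E\cdot E$.
\end{proposition}

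Theorem \ref{even} follows at once from this and Theorem \ref{plane}. The second proposition is the uncertainty principle.

\begin{proposition}\label{fup}
There are $\beta\in(0,\frac14)$ and $C$ with the following property. Let $\mu$ and $\nu$ be measures carried by $[0,1)$ and $[2,3)$ respectively, with $\mu(I),\nu(I)\le|I|^{1/2-\beta}$ for all intervals $I$. Then for $R\geq1$ the operator
$$
Tg(x)=\int (y-x)^{iR}g(y)\,d\nu(y)
$$
satisfies $\|T\|_{L^2(\nu)\to L^2(\mu)}\le CR^{-2\beta}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{plane} using Proposition \ref{fup}]
Put $\alpha=\frac32-\beta$. After rotating $F$ by a right angle, we may replace $p\cdot q$ by $\det(p,q)$. Take $\alpha$-Frostman measures on the two sets. Since $\alpha>1$, they vanish on lines, so we can pick a point in each support with the two points linearly independent. A linear map sends these points to $(1,\frac12)$ and $(1,\frac52)$, and it multiplies all determinants by a nonzero constant.

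Restrict to small neighborhoods of the two points, and write $p=e^a(1,x)$ and $q=e^b(1,y)$. This gives nonzero $\alpha$-Frostman measures $\mu$ and $\nu$ in the variables $(x,a)$ and $(y,b)$. Since $\log\det(p,q)=a+b+\log(y-x)$, it suffices to show that
$$
M(r):=\iint e^{ir(a+b)}(y-x)^{ir}\,d\mu(x,a)\,d\nu(y,b)
$$
belongs to $L^2(\R)$. By symmetry we only consider $r\in[R,2R]$ with $R\ge1$.

Let $K_r(x,y)=\chi_1(x)\chi_2(y)(y-x)^{ir}$. Here $\chi_1\in C_c^\infty(0,1)$ and $\chi_2\in C_c^\infty(2,3)$ equal $1$ on the projections of the two supports. Fix an even Schwartz function $\varphi$ with $\hat\varphi=1$ on $[-3,3]$ and $\supp\hat\varphi\subset[-4,4]$. Put $\varphi_R=R\varphi(R\,\cdot)$ and
$$
f_r(x)=\int\varphi_R(x-x')e^{ira}\,d\mu(x',a),\qquad w(x)=\int|\varphi_R(x-x')|\,d\mu(x',a).
$$
Define $g_r$ and $w'$ from $\nu$ in the same way. The function $\hat K_r$ decays rapidly off $[-3R,3R]^2$, so
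$$
M(r)=\iint K_r(x,y)f_r(x)g_r(y)\,dx\,dy+O(R^{-10}).
$$
We have $|f_r|\le w$ and $|g_r|\le w'$. The measures $w\,dx$ and $w'dy$ have bounded mass and are $(\alpha-1)$-Frostman, uniformly in $R$. By Plancherel's theorem,
\begin{equation}\label{avg}
\int_R^{2R}\big(\|f_r\|_2^2+\|g_r\|_2^2\big)\,dr\lesssim\int_{|\zeta|\le5R}\big(|\hat\mu|^2+|\hat\nu|^2\big)\,d\zeta\lesssim R^{2-\alpha}.
\end{equation}

Let $H=\{w>R^{1/2-2\beta}\}$ be the set of heavy directions. Since $\partial_x\partial_y\log(y-x)\neq0$, H\"ormander's theorem \cite[Chapter IX, \S1]{St} shows that $K_r$ is the kernel of an operator on $L^2(\R)$ of norm $\lesssim R^{-1/2}$. Hence the light part obeys
$$
\Big|\iint K_r\,1_{H^c}f_r\,g_r\Big|^2\lesssim R^{-1}\|g_r\|_2^2\int_{H^c}w^2\lesssim R^{-1/2-2\beta}\|g_r\|_2^2 .
$$
For the heavy part, apply Proposition \ref{fup} to small multiples of $w\,dx$ on $[0,1)$ and $w'dy$ on $[2,3)$:
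$$
\Big|\iint K_r\,1_Hf_r\,g_r\Big|^2\lesssim R^{-4\beta}\int_H\frac{|f_r|^2}{w}\int\frac{|g_r|^2}{w'}\lesssim R^{-1/2-2\beta}\|f_r\|_2^2 .
$$
With \eqref{avg} this gives $\int_R^{2R}|M|^2\lesssim R^{3/2-\alpha-2\beta}=R^{-\beta}$, which is summable over dyadic $R$.
\end{proof}

The third proposition is one step of the construction in odd dimensions. Let $\Omega$ be the open ball $B(e_1,\frac1{10})\subset\R^d$, so that $\Omega\cdot\Omega\subset[\frac12,2]$. For a difference of measures $\mu$ and a compact set $K$, put
\begin{gather*}
\|\mu\|_s^2=\int|\hat\mu(\xi)|^2(1+|\xi|)^{s-d}\,d\xi,\\
D_\epsilon(K)=\{x\cdot y:\ x,y\in K,\ \text{and } x=y\text{ or }|x-y|\ge\epsilon\}.
\end{gather*}
The norms increase with $s$. For $0<s<d$, a nonzero measure with $\|\mu\|_s<\infty$ has support of dimension at least $s$.

\begin{proposition}\label{step}
Let $d\geq3$ be odd, $k=\frac{d+1}2$, $0<s<k$ and $\epsilon>0$. Let $\mu$ be a measure supported in an open set $U\subset\Omega$, with $\|\mu\|_s<\infty$. Then there is a $k$-Frostman measure $\mu'$ supported in $U$ with
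$$
\|\mu'-\mu\|_s<\epsilon\qquad\text{and}\qquad|D_\epsilon(\supp\mu')|<\epsilon .
$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{odd} using Proposition \ref{step}]
Let $U_0=\Omega$, and let $\mu_0$ be a smooth measure supported in $U_0$ with $\|\mu_0\|_1=2$. Given $\mu_{n-1}$ and $U_{n-1}$, apply the proposition with $s=k-\frac1n$ and $\epsilon=2^{-n}$ to get $\mu_n$. This can be repeated, because $k$-Frostman measures have finite norms $\|\cdot\|_s$ for all $s<k$.

As closed neighborhoods $K'$ shrink to a compact set $K$, the compact sets $D_\epsilon(K')$ decrease to $D_\epsilon(K)$. So there is an open set $U_n\supset\supp\mu_n$ with $\overline{U_n}\subset U_{n-1}$ and $|D_{2^{-n}}(\overline{U_n})|<2^{-n}$. Put $E=\bigcap_n\overline{U_n}$. The set $E\cdot E$ is the increasing union of the sets $D_{2^{-n}}(E)$, whose measures tend to $0$. Thus $|E\cdot E|=0$.

The sequence $\mu_n$ converges in $\|\cdot\|_s$ for each $s<k$. Its limit is a positive distribution supported in $E$, with $\|\cdot\|_1$-norm at least $1$. Hence $\dim(E)\ge k$, and equality holds by \eqref{known}.
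\end{proof}

\section{Orthogonal projections and Proposition \ref{reduce}}

Let $(A,B)$ be a uniformly random pair of mutually orthogonal subspaces of $\R^{2m}$, each of dimension $m-1$. Let $L=(A\oplus B)^\perp$, which is a plane. On $B^\perp$, the projection onto the $(\frac d2+1)$-dimensional space $A^\perp$ coincides with $P_L$. Therefore
\begin{equation}\label{preserve}
x\cdot y=P_Lx\cdot P_Ly\qquad\text{for } x\in B^\perp,\ y\in A^\perp .
\end{equation}
It suffices to find $(A,B)$ such that both $P_L(E\cap B^\perp)$ and $P_L(E\cap A^\perp)$ have dimension at least $s$.

Choose $\alpha$ with $m-1+s<\alpha<\dim(E)$, so that $\alpha>m$. After a rotation and a dilation, $E$ carries an $\alpha$-Frostman probability measure $\mu$ supported in $\Omega$. For small $\epsilon>0$ put
$$
\mu_B^\epsilon=\epsilon^{1-m}\mu|_{\{|P_Bx|\le\epsilon\}},\qquad f_B=\mu_B^\epsilon(\R^d),
$$
and define $\mu_A^\epsilon$ and $f_A$ likewise. All constants below are independent of $\epsilon$.

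\subsection{Energy of the slices}
If $W$ is a random $j$-dimensional subspace of $\R^n$, with $j<n$, and $e$ is a unit vector, then
\begin{equation}\label{prob}
\PP(|P_We|\le t)\sim t^j,\qquad 0<t\le1 .
\end{equation}
For orthonormal $e,e'$ and $t\le\frac12$ we also have
$$
\PP(|P_Be|\le t,\ |P_Be'|\le t')\lesssim(tt')^{m-1}.
$$
To see this, fix $B$ and let $(e,e')$ be random. Given $e$ with $|P_Be|\le\frac12$, the vector $e'$ is uniform on the unit sphere of $e^\perp$, and the $m-1$ singular values of $P_B:e^\perp\to B$ are at least $\frac12$.

It follows that two points $x,y\in\Omega$ both satisfy $|P_B\,\cdot|\le\epsilon$ with probability $\lesssim\epsilon^{2(m-1)}\operatorname{dist}(y,\R x)^{1-m}$. For $t\le\rho$, the points $y$ with $|x-y|\le\rho$ and $\operatorname{dist}(y,\R x)\le t$ have $\mu$-measure $\lesssim\rho t^{\alpha-1}$. Summing over dyadic $t$ and $\rho$ gives
\begin{equation}\label{energy}
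\EE\iint|x-y|^{-s}\,d\mu_B^\epsilon\,d\mu_B^\epsilon\lesssim\sum_{t\le\rho\le1}\rho^{1-s}t^{\alpha-m}\lesssim1 .
\end{equation}
In particular $\EE f_B^2\lesssim1$.

Given $B$, the plane $L$ is uniformly distributed in $B^\perp$. Since $s<2$, \eqref{prob} gives $\EE(|P_Lz|^{-s}\mid B)\lesssim|P_{B^\perp}z|^{-s}$. If $x,y\in\supp\mu_B^\epsilon$, then $|x-y|\le|P_{B^\perp}(x-y)|+2\epsilon$. So \eqref{energy} implies
\begin{equation}\label{penergy}
\EE\iint\big(|P_L(x-y)|+\epsilon\big)^{-s}\,d\mu_B^\epsilon\,d\mu_B^\epsilon\lesssim1 .
\end{equation}
The same estimates hold with $A$ in place of $B$.

\subsection{Choice of the subspaces}
By \eqref{prob}, $\EE f_B\sim1$. If $f_B>0$, then $|P_{B^\perp}y|\ge\frac12$ for all $y\in\Omega$. Applying \eqref{prob} inside $B^\perp$, we get $\EE(f_A\mid B)\sim1$ on the event $f_B>0$. Thus $\EE f_Af_B\sim1$, while for $M\geq1$,
$$
\EE\big(f_Af_B\,1_{f_B\notin[1/M,M]}\big)\lesssim\EE\big(f_B\,1_{f_B\notin[1/M,M]}\big)\lesssim M^{-1}.
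$$
The same bound holds with $A$ and $B$ exchanged. So for a fixed large $M$, both $f_A$ and $f_B$ lie in $[1/M,M]$ with probability $\gtrsim1$. By Markov's inequality, with probability $\gtrsim1$ the double integral in \eqref{penergy} and its analogue for $A$ are also bounded by a fixed constant.

Since these probabilities are bounded below, some pair $(A,B)$ has all these properties along a sequence $\epsilon\to0$. Weak limits of $\mu_B^\epsilon$ and $\mu_A^\epsilon$ along a subsequence are nonzero measures on $E\cap B^\perp$ and $E\cap A^\perp$. Their images under $P_L$ have finite $s$-energy. By \eqref{preserve}, this proves Proposition \ref{reduce}.

\section{Discretized projections and Proposition \ref{fup}}

We use Bourgain's projection theorem \cite{B} in the form given by He \cite[Theorem 1]{He}. We need only the following planar case. Write $\pi_x(z)=z_2-xz_1$.

\begin{theorem}[Bourgain]\label{bourgain}
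There is $\epsilon_0>0$ such that the following holds for small $\delta$. Let $Z\subset B(0,1)\subset\R^2$, and let $\omega$ be a probability measure on $[0,1]$. Assume that $N_\delta(Z)\ge\delta^{-1+\epsilon_0}$ and that, for all $z$, $x$ and $\rho\ge\delta$,
$$
N_\delta(Z\cap B(z,\rho))\le\delta^{-\epsilon_0}\rho^{1/2}N_\delta(Z),\qquad\omega(B(x,\rho))\le\delta^{-\epsilon_0}\rho^{1/2}.
$$
Then for all $x$ outside a set of $\omega$-measure at most $\delta^{\epsilon_0}$, every $Z'\subset Z$ with $N_\delta(Z')\ge\delta^{\epsilon_0}N_\delta(Z)$ satisfies $N_\delta(\pi_xZ')\ge\delta^{-1/2-\epsilon_0}$.
\end{theorem}

Suppose that Proposition \ref{fup} fails. Then for each $n\geq5$ it fails with $\beta=\frac1n$ and $C=n$, for some $\mu,\nu,R$ depending on $n$. Since $\|T\|\le1$, we have $R\to\infty$. In this section $A\lessapprox B$ means $A\le R^{o(1)}B$ as $n\to\infty$. Thus
\begin{equation}\label{contra}
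\|T\|\gtrapprox1,\qquad\text{and}\qquad\mu(I),\nu(I)\lessapprox|I|^{1/2}\quad\text{for }|I|\ge\tfrac1{2R}.
\end{equation}

\subsection{Branching functions}
We first make the measures uniform, as in Keleti--Shmerkin \cite{KS}. For $u\in[0,1]$, an interval of \emph{level} $u$ is a half-open dyadic interval with length in $(\frac12R^{-u},R^{-u}]$. Let $I_u(x)$ be the one containing $x$.

The points with $\mu(I_1(x))<R^{-10}$ have total mass $\lesssim R^{-9}$, so they contribute $O(R^{-4})$ to $\|T\|$. Sort the other points by the dyadic sizes of $\mu(I_{l/N}(x))$ for $0\le l\le N$. Here $N\to\infty$ so slowly that the number of classes is $R^{o(1)}$. Do the same for $\nu$. For some pair of classes $X,Y$, the operator $1_XT1_Y$ still has norm $\gtrapprox1$. In particular $\mu(X),\nu(Y)\gtrapprox1$.

After passing to a subsequence, there are nondecreasing $1$-Lipschitz functions $F,G$ on $[0,1]$ such that
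$$
\mu(I_u(x))=R^{-F(u)+o(1)},\qquad\nu(I_u(y))=R^{-G(u)+o(1)},
$$
uniformly in $x\in X$, $y\in Y$ and $u$. Indeed, at the levels $l/N$ the number of intervals meeting $X$ is, up to $R^{o(1)}$, the reciprocal of their common mass. This gives the Lipschitz bound up to $o(1)$, and monotonicity takes care of the other levels. By \eqref{contra},
\begin{equation}\label{FG}
F(0)=G(0)=0,\qquad F(u)\ge u/2,\qquad G(u)\ge u/2 .
\end{equation}

\subsection{Linearization}
Fix $u,v,\eta>0$ with
\begin{equation}\label{window}
u+v+\eta=1,\qquad\eta<\min(u,v),
\end{equation}
and put
$$
\delta=R^{-\eta},\qquad\sigma_\mu=\frac{F(u+\eta)-F(u)}{\eta},\qquad\sigma_\nu=\frac{G(v+\eta)-G(v)}{\eta}.
$$
Let $I$ range over the intervals of level $u$ meeting $X$, and $J$ over the intervals of level $v$ meeting $Y$. There are $\lessapprox R^{F(u)}$ of the former and $\lessapprox R^{G(v)}$ of the latter. Denote their left endpoints by $x_I$ and $y_J$.

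Let $\mu^I$ be the image of $R^{F(u)}\mu|_{I\cap X}$ under $x\mapsto p=R^u(x-x_I)$. Let $\nu^J$ be the image of $R^{G(v)}\nu|_{J\cap Y}$ under $y\mapsto q=R^v(y-y_J)$. These are measures on $[0,1]$ of mass $\lessapprox1$. They give intervals of length $\delta$ mass $\lessapprox\delta^{\sigma_\mu}$ and $\lessapprox\delta^{\sigma_\nu}$ respectively.

Let $T_{IJ}:L^2(\nu^J)\to L^2(\mu^I)$ be the operator with kernel $(y-x)^{iR}$. The squared norm of a block operator is at most the sum of the squared norms of its blocks. Together with Cauchy--Schwarz, this gives
$$
1\lessapprox R^{-F(u)-G(v)}\sum_{I,J}\|T_{IJ}\|^2,\qquad\text{hence}\qquad1\lessapprox R^{-F(u)-G(v)}\sum_{I,J}\|T_{IJ}\|^4 .
$$
We bound $\|T_{IJ}\|^4$ by the trace of $(T_{IJ}^*T_{IJ})^2$. Since $\partial_x\partial_y\log(y-x)=(y-x)^{-2}$, the phase in this trace is
$$
R\log\frac{(y-x)(y'-x')}{(y'-x)(y-x')}=\frac{(p-p')\,\xi}{\delta}+O\big(R^{\eta-\min(u,v)}\big),\qquad\xi:=\frac{q-q'}{(y_J-x_I)^2}.
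$$
By \eqref{window} the error is a fixed negative power of $R$. Define a measure on quadruples $(I,J,q,q')$, of mass $\lessapprox1$, by
$$
\Lambda=R^{-F(u)-G(v)}\sum_{I,J}\delta_{(I,J)}\times\nu^J\times\nu^J ,
$$
where $\delta_{(I,J)}$ is a point mass. We have shown that $\int|\widehat{\mu^I}(\xi/\delta)|^2d\Lambda\gtrapprox1$. So there is $\tau=R^{-o(1)}$ such that
\begin{equation}\label{spec}
\Lambda\{\xi\in\Gamma_I\}\gtrapprox1,\qquad\text{where }\ \Gamma_I=\{\xi\in[-1,1]:|\widehat{\mu^I}(\xi/\delta)|\ge\tau\}.
\end{equation}
The function $\widehat{\mu^I}$ is $R^{o(1)}$-Lipschitz, and
$$
\int_{|\zeta|\le2/\delta}|\widehat{\mu^I}(\zeta)|^2\,d\zeta\lesssim\delta^{-1}(\mu^I\times\mu^I)\{|p-p'|\le\delta\}\lessapprox\delta^{\sigma_\mu-1}.
$$
Therefore
\begin{equation}\label{cover}
N_\delta(\Gamma_I)\lessapprox\delta^{\sigma_\mu-1}.
\end{equation}

\subsection{Choice of scales}
For fixed $I,J,q'$, it follows from \eqref{cover} that the points $q$ with $\xi\in\Gamma_I$ have $\nu^J$-measure $\lessapprox\delta^{\sigma_\mu+\sigma_\nu-1}$. By \eqref{spec}, $\sigma_\mu+\sigma_\nu\le1$ whenever \eqref{window} holds.

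The function $\Psi(t)=F(t)-G(1-t)-t$ satisfies
$$
\Psi(u+\eta)-\Psi(u)=\eta(\sigma_\mu+\sigma_\nu-1).
$$
Hence $\Psi$ is nonincreasing on $(0,1)$, and by continuity on $[0,1]$. But \eqref{FG} gives $\Psi(0)=-G(1)\le-\frac12\le F(1)-1=\Psi(1)$. So $\Psi$ is constant. We conclude that $G(1)=\frac12$, and that $\sigma_\mu+\sigma_\nu=1$ whenever \eqref{window} holds.

The continuous function $D(t)=G(t)-t/2$ is nonnegative and vanishes at $0$ and $1$. We claim that $u,v,\eta$ can be chosen as in \eqref{window} with
$$
D(v)=D(v+\eta)=\min_{[v,v+\eta]}D .
$$
If $D$ equals its maximum on an interval, take a short subinterval of it. Otherwise the maximum is attained at some $t_0\in(0,1)$, and there are $t_1<t_0<t_2$ arbitrarily close to $t_0$ with $D(t_i)<D(t_0)$. Let $(v,v+\eta)$ be the component of $\{D>\max_iD(t_i)\}$ containing $t_0$. This proves the claim.

With this choice, $\sigma_\mu=\sigma_\nu=\frac12$, and
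\begin{equation}\label{local}
\nu^J(B(q,\rho))\lessapprox\rho^{1/2}\qquad\text{for all }q\text{ and all }\rho\ge\delta .
\end{equation}

\subsection{The contradiction}
By \eqref{local}, there is $\tau'=R^{-o(1)}$ such that \eqref{spec} remains true after restricting $\Lambda$ to $|q-q'|\ge\tau'$. On this set put
$$
z=|q-q'|^{-1/2}(1,y_J)\in\R^2,\qquad\text{so that}\qquad\pi_{x_I}(z)=|\xi|^{-1/2}.
$$
The point $z$ does not depend on $I$. So the image of the restricted measure under $(I,J,q,q')\mapsto(x_I,z)$ is a product $\omega\times\lambda$, where $\omega$ gives mass $R^{-F(u)}$ to each $x_I$. The measure $\lambda$ lives in a ball of radius $R^{o(1)}$. For $\rho\ge\delta$ we have
\begin{equation}\label{noncon}
\omega(B(x,\rho))\lessapprox\rho^{1/2},\qquad\lambda(B(z,\rho))\lessapprox\rho .
\end{equation}
The first bound follows from \eqref{contra}, since $\mu(I)=R^{-F(u)+o(1)}$ and $|I|\le\delta$. For the second, a ball of radius $\rho$ confines each of $y_J$ and $|q-q'|$ to an interval of length $O(\rho)$. The first condition holds for $\lessapprox\rho^{1/2}R^{G(v)}$ intervals $J$, by \eqref{contra}. The second costs a further factor $\rho^{1/2}$, by \eqref{local}.

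Put $S_{x_I}=\{|\xi|^{-1/2}:\xi\in\Gamma_I,\ |\xi|\ge\tau'/9\}$. By \eqref{spec} and \eqref{cover},
\begin{equation}\label{final}
N_\delta(S_x)\lessapprox\delta^{-1/2},\qquad(\omega\times\lambda)\{(x,z):\pi_x(z)\in S_x\}\gtrapprox1 .
\end{equation}
Sort the squares of a $\delta$-grid by the dyadic size of their $\lambda$-mass, ignoring those of mass less than $\delta^3$. For one of the $O(\log R)$ classes, with union $Z$, the second bound in \eqref{final} holds with $z$ restricted to $Z$. Then $\lambda(Z)\gtrapprox1$, and \eqref{noncon} yields
$$
N_\delta(Z)\gtrapprox\delta^{-1},\qquad N_\delta(Z\cap B(z,\rho))\lessapprox\rho\,N_\delta(Z)\quad(\rho\geq\delta).
$$
Moreover, for a set of $x$ of $\omega$-measure $\gtrapprox1$, the set $Z_x=Z\cap\pi_x^{-1}S_x$ has $\lambda(Z_x)\gtrapprox1$. For these $x$ we have $N_\delta(Z_x)\gtrapprox N_\delta(Z)$, while $N_\delta(\pi_xZ_x)\lessapprox\delta^{-1/2}$.

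Normalizing $\omega$ and shrinking $Z$ into the unit ball changes these bounds by factors $R^{o(1)}$. Since $\eta$ is fixed, such factors are $\delta^{-o(1)}$. For large $n$ this contradicts Theorem \ref{bourgain}, and Proposition \ref{fup} is proved.

\section{Construction of the set and Proposition \ref{step}}

In this section $d=2k-1$ and $0<s<k$, and all measures are supported in $\Omega$. A measure is \emph{flat on $V$} if $V$ is a $k$-dimensional linear subspace and the measure has bounded density with respect to Lebesgue measure on $V$. Finite sums of flat measures are $k$-Frostman.

\subsection{Two approximations}
Suppose that $\mu_n\to\mu$ weakly and that the $\mu_n$ are $k$-Frostman with a common constant. Then
\begin{equation}\label{conv}
\|\mu_n-\mu\|_s\to0 .
\end{equation}
Indeed, $\hat\mu_n\to\hat\mu$ boundedly and pointwise, and the norms $\|\mu_n\|_t$ are bounded for $s<t<k$.

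\begin{lemma}\label{discs}
Assign to each $x\in\Omega$ a $k$-dimensional linear subspace $W(x)$ containing $x$. Let $\|\mu\|_s<\infty$ and $\epsilon>0$. Then there is a finite sum $\mu'=\sum_l\mu_l$, supported in the $\epsilon$-neighborhood of $\supp\mu$, with $\|\mu'-\mu\|_s<\epsilon$. Each $\mu_l$ is flat on some $W(x)$ and has support of diameter less than $\epsilon$.
\end{lemma}

\begin{proof}
After mollifying, we may assume that $\mu$ has a bounded density on $\R^d$. Take a grid of cubes $Q$ of side $\rho$, with centers $x_Q$. Spread the mass $\mu(Q)\lesssim\rho^d$ uniformly over the disc $W(x_Q)\cap B(x_Q,\rho/2)$. The resulting measure gives a ball of radius $r$ mass $\lesssim\rho^{d-k}r^k$ if $r\le\rho$, and mass $\lesssim\min(r^d,1)$ if $r\geq\rho$. It converges weakly to $\mu$ as $\rho\to0$, so \eqref{conv} applies.
\end{proof}

\begin{lemma}\label{thin}
Let $\mu$ be flat on $V$ and let $\eta>0$. Let $\ell$ be a smooth function near $\supp\mu$ whose gradient along $V$ does not vanish. Then there are measures $\mu_\delta$, flat on $V$, such that $\|\mu_\delta-\mu\|_s\to0$ as $\delta\to0$ and
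$$
\supp\mu_\delta\subset\supp\mu\cap\{\ell\in\delta\Z+[-\eta\delta,\eta\delta]\}.
$$
\end{lemma}

\begin{proof}
Let $\psi\ge0$ be continuous and $1$-periodic, with mean $1$ and support in $\Z+[-\eta,\eta]$. Put $\mu_\delta=\psi(\ell/\delta)\mu$. For continuous $g$, the image of $g\mu$ under $\ell$ is absolutely continuous, so $\int g\,d\mu_\delta\to\int g\,d\mu$. The densities are bounded uniformly in $\delta$, so \eqref{conv} applies.
\end{proof}

\subsection{One pair of pieces}
The next lemma is the place where we use that $d$ is odd.

\begin{lemma}\label{pair}
Let $\|\mu\|_s<\infty$, let $\nu\neq0$ be flat on $V$, and let $\epsilon>0$. Then there are a finite sum $\mu'$ of flat measures and a measure $\nu'$ flat on $V$ such that:
\begin{itemize}
\item $\supp\mu'$ lies in the $\epsilon$-neighborhood of $\supp\mu$, and $\supp\nu'\subset\supp\nu$;
\item $\|\mu'-\mu\|_s+\|\nu'-\nu\|_s<\epsilon$;
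\item $|\supp\mu'\cdot\supp\nu'|<\epsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $V$ meets $\Omega$, we have $P_Vx\neq0$ for $x\in\Omega$. So $W(x)=V^\perp\oplus\R P_Vx$ contains $x$ and has dimension $d-k+1=k$. By Lemma \ref{discs}, we may assume that $\mu=\sum_{l=1}^N\mu_l$, where $\mu_l$ is flat on $V^\perp\oplus\R a_l$ for a unit vector $a_l\in V$. For $x\in\supp\mu_l$ and $y\in\supp\nu$ we have
\begin{equation}\label{factor}
x\cdot y=(x\cdot a_l)(y\cdot a_l)\in[\tfrac12,2].
\end{equation}
In particular neither factor vanishes.

Fix $\eta$ much smaller than $\epsilon/N$. For $l=1,\dots,N$ in turn, apply Lemma \ref{thin} both to $\mu_l$ and to the current version of $\nu$. Use the function $\ell(z)=\log|z\cdot a_l|$ and the same $\delta=\delta_l<1$ for the two measures. If each $\delta_l$ is small enough, the total change in norm is as small as we wish.

The supports only shrink in this process. By \eqref{factor}, at the end every $x\in\supp\mu_l$ and $y\in\supp\nu$ satisfy
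$$
\log(x\cdot y)\in\big(\delta_l\Z+[-2\eta\delta_l,2\eta\delta_l]\big)\cap[-1,1].
$$
So the dot products lie in a set of measure $O(N\eta)$.
\end{proof}

\subsection{Proof of Proposition \ref{step}}
By Lemma \ref{discs}, with any choice of $W(x)$, we can approximate $\mu$ within $\epsilon/4$ by a sum $\sum_{j=1}^N\nu_j$ with $\nu_j$ flat on $V_j$. Apply Lemma \ref{thin} to each $\nu_j$ with $\ell(x)=|x|^2$, changing the sum by less than $\epsilon/4$. Writing $K_j=\supp\nu_j$, we can arrange that
\begin{equation}\label{open}
K_j\subset U,\qquad\operatorname{diam}K_j<\epsilon,\qquad\big|\{|x|^2:x\in K_1\cup\dots\cup K_N\}\big|<\epsilon/2 .
\end{equation}
We may assume that all the $\nu_j$ are nonzero, and small changes in norm keep them so.

Go through the pairs $i<j$ in order of increasing $j$. At the pair $(i,j)$, replace $(\nu_i,\nu_j)$ by the output of Lemma \ref{pair}, with $\nu_j$ in the role of the flat measure, so that
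\begin{equation}\label{done}
|K_i\cdot K_j|<\epsilon/N^2 .
\end{equation}
The order makes this legitimate. The measure $\nu_j$ leaves $V_j$ only at a pair $(j,j')$ with $j'>j$, and by then all pairs $(i,j)$ have been treated.

The finitely many conditions \eqref{open} and \eqref{done} survive when the compact sets are replaced by small enough neighborhoods. So if the parameter in Lemma \ref{pair} is small enough at each step, all earlier conditions are preserved, and the total change in norm is less than $\epsilon/2$.

Let $\mu'$ be the final sum. It is $k$-Frostman, it is supported in $U$, and $\|\mu'-\mu\|_s<\epsilon$. Two points of its support at distance at least $\epsilon$ lie in different sets $K_i,K_j$. Hence $|D_\epsilon(\supp\mu')|<\epsilon/2+\binom N2\epsilon/N^2<\epsilon$. This proves Proposition \ref{step}, and with it Theorem \ref{odd}.

\section{Further comments}

\subsection{The role of parity}
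The factorization \eqref{factor} pairs a subspace of dimension $k$ with one of dimension $d-k+1$. For even $d$ the smaller of the two has dimension at most $\frac d2$, so the construction gives nothing beyond the lattice example. In the other direction, the reduction of Section 3 lowers the ambient dimension by an even number, so it cannot reach the plane from an odd dimension.

\subsection{What remains open}
For even $d$ we have only shown that
$$
\frac d2\le s(d)\le\frac{d+1}2-\beta .
$$
By Proposition \ref{reduce}, any improvement of Theorem \ref{plane} passes to all even dimensions without loss. In particular, if $|E\cdot F|>0$ for all compact planar sets $E,F$ of dimension larger than $1$, then $s(d)=\frac d2$ for every even $d$.

\subsection{Areas of triangles}
Apply Theorem \ref{plane} with $F$ equal to the rotation of $E$ by a right angle. It shows that if $E\subset\R^2$ is compact and $\dim(E)>\frac32-\beta$, then the triangles with one vertex at the origin and two in $E$ have a set of areas of positive measure. The exponent provided by \cite{EHI} for this problem is $\frac32$.

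\end{document}
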